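\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[a4paper]{geometry}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Var}{Var}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\Abs}[1]{\Bigl\lvert#1\Bigr\rvert}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbX}{{\mathbb X}}
\newcommand{\bbL}{{\mathbb L}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}

\begin{document}
\title[Real zeros of derivatives of quadratic $L$-functions]{On the limit law for real zeros of derivatives of quadratic $L$-functions}
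\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the number of zeros of $L^{(k)}(s,\chi_d)$ in $[1/2,1]$ as $d$ runs over the fundamental discriminants. For $k=1$, Baker and Montgomery predicted that its typical order is $\log\log\abs{d}$. We determine its limit law: for every $k\geq1$ it satisfies a central limit theorem on the scale $\sqrt{\log\log\abs{d}}$. For $k=1$ the centre is $(\pi\sqrt{2e})^{-1}\log\log\abs{d}$. No unproved hypothesis is assumed. The proof involves Hankel kernels with a Carleman singularity, like the one which Perfekt and Pushnitski associated with the multiplicative Hilbert matrix.
\end{abstract}

\maketitle

\section{Introduction}\label{sec.a}

Let $d$ be a fundamental discriminant, let $\chi_d=(\frac{d}{\cdot})$ be the Kronecker symbol, and let
$$
L(s,\chi_d)=\sum_{n=1}^\infty\chi_d(n)n^{-s}
$$
be the corresponding \emph{quadratic $L$-function}. For $k\geq1$, denote by $R_k(d)$ the number of zeros of $L^{(k)}(s,\chi_d)$ in $[1/2,1]$, counted with multiplicity. We write $\bP_X$ for the uniform probability measure on the fundamental discriminants with $X<\abs{d}\leq2X$, and $\bE_X$ for its expectation. A property holds for \emph{almost all} $d$ if its probability tends to one as $X\to\infty$.

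The function $L(s,\chi_d)$ is not expected to vanish on $[1/2,1]$, but it oscillates there. In their work on Fekete polynomials, Baker and Montgomery \cite{BM} showed that $R_1(d)$ exceeds any fixed number for almost all $d$, and they conjectured that $R_1(d)\asymp\log\log\abs{d}$ for almost all $d$. The best bounds in the literature are the following, where $\log_j$ is the $j$-fold logarithm. The lower one is due to Klurman, Lamzouri and Munsch \cite{KLM}, and the upper one to Lamzouri and Nath \cite{LN}.

\begin{theoremA}
For almost all $d$,
$$
\frac{\log_2\abs{d}}{\log_4\abs{d}}\ll R_1(d)\ll(\log_2\abs{d})(\log_3\abs{d}).
$$
\end{theoremA}

This paper is concerned with two problems that lie beyond the order of magnitude:
\begin{itemize}
\item
Does $R_1(d)$ obey an asymptotic formula, and how does it fluctuate?
\item
Where are the zeros? It is shown in \cite{LN} that $100\%$ of them lie away from $1/2$, but only under unproved assumptions.
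\end{itemize}
We solve both problems, for derivatives of every order.

\begin{theorem}\label{thm.a1}
For every $k\geq1$ there are constants $c_k>0$ and $\sigma_k>0$ such that for all $t\in\bbR$,
$$
\lim_{X\to\infty}\bP_X\biggl(\frac{R_k(d)-c_k\log\log\abs{d}}{\sigma_k\sqrt{\log\log\abs{d}}}\leq t\biggr)=\frac1{\sqrt{2\pi}}\int_{-\infty}^te^{-u^2/2}du.
$$
For the first derivative,
$$
c_1=\frac1{\pi\sqrt{2e}}=0.1365\ldots.
$$
\end{theorem}

For $x\geq0$, let $R_k(d;x)$ be the number of zeros of $L^{(k)}(s,\chi_d)$ with $\frac12+e^{-x}\leq s\leq1$.

\begin{theorem}\label{thm.a2}
Let $k\geq1$ and $\ell=\log\log X$.
\begin{enumerate}[\rm (i)]
\item
For almost all $d$, the number of zeros of $L^{(k)}(s,\chi_d)$ in $[\frac12,\frac12+\frac1{\log X}]$ is at most $(\log_3X)^C$, where $C$ is an absolute constant.
\item
Under $\bP_X$, the random function
$$
\alpha\mapsto\frac{R_k(d;\alpha\ell)-c_k\alpha\ell}{\sigma_k\sqrt\ell},\quad0\leq\alpha\leq1,
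$$
converges in law to standard Brownian motion in the Skorokhod space $D[0,1]$.
\end{enumerate}
\end{theorem}

Thus the prediction of Baker and Montgomery is sharpened to $R_1(d)\sim c_1\log\log\abs{d}$ for almost all $d$. Moreover, unconditionally, only a vanishing proportion of the zeros lie within $(\log\abs{d})^{-1+o(1)}$ of $1/2$. The constant $c_k$ is a $k$-dimensional integral, see \eqref{d2}. We have no closed form for $\sigma_k$, and we do not estimate the rate of convergence.

Real zeros of Dirichlet series with independent random coefficients have been studied before. Their expected number in the Gaussian case was found by Aymone, Fr\'ometa and Misturini \cite{AFM}. Convergence to a Gaussian analytic function on a single scale was proved by Buraczewski, Dong, Iksanov and Marynych \cite{BDIM}. For quadratic characters, \cite{BM} and \cite{KLM} compare the values of $L'/L$ at well separated points with independent Gaussian variables.

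The new ingredients here are:
\begin{itemize}
\item
a coupling of $L'/L$ with a stationary Gaussian process on nearly all scales at once, accurate enough to preserve the number of zeros;
\item
an estimate at the central point, valid for the full family of fundamental discriminants, which makes the remaining zeros negligible even in comparison with $\sqrt{\log\log X}$.
\end{itemize}

\section{The strategy of the proof}\label{sec.b}

Throughout, $k$ is fixed, implied constants may depend on $k$, $X$ is large, and $p$ denotes a prime. We put
$$
\ell=\log\log X,\qquad U=\tfrac12\log X,\qquad L_d(z)=L(\tfrac12+z,\chi_d).
$$

\subsection{Reduction to Hankel kernels}

The covariance kernels below resemble a kernel studied by Perfekt and Pushnitski \cite{PP}. They wrote the multiplicative Hilbert matrix $\{(\sqrt{mn}\log(mn))^{-1}\}_{m,n\geq2}$ as $\calN\calN^*$, where
$$
(\calN^*x)(t)=\sum_{n\geq2}x_nn^{-\frac12-t},\quad t>0,
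$$
and passed to $\calN^*\calN$. This is the integral Hankel operator with the kernel $\zeta(1+t_1+t_2)-1$. Its behaviour is dictated by the pole of $\zeta$, which gives it the singularity of the Carleman kernel $1/(t_1+t_2)$.

If the $x_n$ are orthonormal random variables, then $\calN^*\calN$ is the covariance operator of the random Dirichlet series $\calN^*x$. We meet similar covariances, first for $L_d$ and then for $L_d'/L_d$. The scattering theory of \cite{PP} will not be needed.

Let $\bbX$ be the random completely multiplicative function such that the $\bbX(p)$ are independent, $\bbX(p)=0$ with probability $1/p$, and otherwise $\bbX(p)=\pm1$ with equal probabilities. Put
$$
\bbL(z)=\sum_{n\geq1}\bbX(n)n^{-\frac12-z},\quad\Re z>0.
$$
Let $\bbL_v(z)$ be the same sum over the integers with no prime factor $\leq v$, so that $\bbL=\bbL_{3/2}$. Since $\bE\,\bbX(mn)=0$ unless $mn$ is a square, these series converge in mean square, uniformly on vertical lines. The squares add two poles to the covariance kernel. The next lemma says that after multiplication by $z$ only the Carleman singularity is left.

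\begin{lemma}\label{lma.b1}
Let $v\geq3/2$ and $\lambda=\log v$. For $\Re z_1>0$ and $\Re z_2>0$,
$$
\bigl|z_1z_2\,\bE\,\bbL_v(z_1)\overline{\bbL_v(z_2)}\bigr|\ll\frac{(2+\lambda\abs{z_1})^8(2+\lambda\abs{z_2})^8}{\lambda^3\abs{z_1+\overline{z_2}}}.
$$
\end{lemma}

\begin{proof}
The expectation equals
$$
\prod_{p>v}\bigl(1+p^{-1-2z_1}+p^{-1-2\overline{z_2}}+p^{-1-z_1-\overline{z_2}}+O(p^{-2})\bigr).
$$
Its modulus is therefore
$$
\ll\abs{\zeta_v(1+2z_1)\zeta_v(1+2\overline{z_2})\zeta_v(1+z_1+\overline{z_2})},\qquad\zeta_v(s)=\zeta(s)\prod_{p\leq v}(1-p^{-s}).
$$
For $\Re z\geq0$ we have $\abs{p^{-z}-1}\leq\min\{2,\abs{z}\log p\}$, so Mertens' estimates give
\begin{equation}
\sum_{p\leq v}\frac{\abs{p^{-z}-1}}p\leq2\log(2+\abs{z}\log v)+O(1).
\label{b1}
\end{equation}
Also $\abs{\zeta(1+z)}\leq(1+\abs{z})^2/\abs{z}$. Hence $\abs{\zeta_v(1+z)}\ll(2+\lambda\abs{z})^4/(\lambda\abs{z})$, and we apply this to each of the three factors.
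\end{proof}

\subsection{Some heuristics}

Expanding the Euler product formally, and noting that the squares of primes contribute about $1/(2z)$, one expects that
$$
-\frac{L_d'}{L_d}(z)\approx\frac1{2z}+\sum_p\frac{\chi_d(p)\log p}{p^{1/2+z}},\quad z\to0^+.
$$
For orthonormal coefficients, the covariance of the last sum is again a Hankel kernel:
$$
\sum_p\frac{(\log p)^2}{p^{1+z_1+z_2}}=\frac1{(z_1+z_2)^2}+O(1).
$$
The singular part is homogeneous, like the Carleman kernel. So in the variable $x=-\log z$ one should see a stationary process, running for a time of about $\ell$. Our task is to justify this with an error of $o(\sqrt\ell)$ zeros.

\subsection{Approximation by an Euler product}

Put $y=X^{1/6}$ and
$$
P_d(z)=\prod_{p\leq y}\Bigl(1-\frac{\chi_d(p)}{p^{1/2+z}}\Bigr)^{-1},\qquad B=\sum_{p\leq y}\frac{\chi_d(p)}{\sqrt p},\qquad Q_d=\sqrt U\,e^B.
$$

\begin{theorem}\label{thm.b2}
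\begin{enumerate}[\rm (i)]
\item
Uniformly for $\Re z\geq0$,
$$
\bE_X\log^+\abs{L_d(z)/Q_d}+\bE_X\bigl|\log\abs{P_d(z)/Q_d}\bigr|\ll\log\ell+\sqrt{\abs{z}U}.
$$
\item
For almost all $d$, the inequality
$$
\abs{L_d(z)/P_d(z)-1}\leq y^{-\Re z/2}
$$
holds for all $z$ with $\abs{\arg z}\leq\pi/4$ and $\abs{z}\geq(\log\ell)^2/U$.
\end{enumerate}
\end{theorem}

For discriminants divisible by $8$, strong results on zeros near $1/2$ were obtained by Conrey and Soundararajan \cite{CS} and by Hough \cite{Hough}, by evaluating mollified second moments. Lemma~\ref{lma.b1} lets us avoid the off-diagonal terms of such moments altogether.

\subsection{The model process}

Let $W$ be a two-sided Brownian motion, and let
\begin{equation}
\xi(x)=\int_{\bbR}\kappa(s-x)\,dW(s),\qquad\kappa(s)=2e^s\exp(-e^s).
\label{b2}
\end{equation}
This is a stationary Gaussian process. With $z_j=e^{-x_j}$, its covariance is
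\begin{equation}
\bE\,\xi(x_1)\xi(x_2)=\frac{4z_1z_2}{(z_1+z_2)^2}=\frac1{\cosh^2((x_1-x_2)/2)}.
\label{b3}
\end{equation}
Define
\begin{equation}
\Xi_1=\tfrac12(1+\xi),\qquad\Xi_{j+1}=\Xi_j'+(j+\Xi_1)\Xi_j,\quad j\geq1.
\label{b4}
\end{equation}
Differentiation shows that the same relations are satisfied by
$$
\xi_d(x)=-2z\frac{L_d'(z)}{L_d(z)}-1,\qquad\Xi_{j,d}(x)=(-z)^j\frac{L_d^{(j)}(z)}{L_d(z)},\qquad z=e^{-x}.
$$
Let $Z_k(x)$ be the number of zeros of $\Xi_k$ in $[0,x]$.

\begin{theorem}\label{thm.b3}
There are $c_k>0$ and $\sigma_k>0$ such that $\bE Z_k(x)=c_kx$ and such that the function $\alpha\mapsto(Z_k(\alpha\ell)-c_k\alpha\ell)/(\sigma_k\sqrt\ell)$ converges in law to Brownian motion in $D[0,1]$ as $\ell\to\infty$. Moreover, $c_1=1/(\pi\sqrt{2e})$.
\end{theorem}

For $k=1$ this concerns level crossings of a Gaussian process, for which central limit theorems are classical; see \cite{AW}. For $k\geq2$ the process $\Xi_k$ is not Gaussian, and we give one proof for all $k$.

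\subsection{The coupling}

The following theorem transfers information from the model to the $L$-functions.

\begin{theorem}\label{thm.b4}
Let $\log\ell\leq Y\leq\ell$. Let $I\subset[100\log Y,\ell-100\log Y]$ be a closed interval with $1\leq\abs{I}\leq Y$, divided into $\lceil\abs{I}\rceil$ equal subintervals. Then $d$, with law $\bP_X$, and $W$ can be defined on one probability space so that, with probability $1-o(1)$:
\begin{enumerate}[\rm (i)]
\item
$L_d(e^{-x})\neq0$ on $I$, and $\abs{\Xi_{k,d}}\geq Y^{-3}$ at the endpoints of the subintervals;
\item
$\Xi_{k,d}$ and $\Xi_k$ have equally many zeros in each subinterval.
\end{enumerate}
\end{theorem}

\subsection{The structure of the paper}

Sections~\ref{sec.c}, \ref{sec.d} and \ref{sec.e} contain the proofs of Theorems~\ref{thm.b2}, \ref{thm.b3} and \ref{thm.b4}. Section~\ref{sec.f} deals with the two ends of $[1/2,1]$ and completes the proofs of the main theorems.

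\section{Approximation by an Euler product: proof of Theorem~\ref{thm.b2}}\label{sec.c}

\subsection{Preliminaries}

Most of the work goes into a bound on the critical line.

\begin{lemma}\label{lma.c1}
For all $t\in\bbR$,
$$
\bE_X\log^+\abs{L_d(it)/Q_d}\ll\log\ell+\sqrt{\abs{t}U}.
$$
\end{lemma}

One-sided bounds of this kind, and their proof by means of truncated exponentials, are due to Radziwi{\l}{\l} and Soundararajan \cite{RS}. Here we cut $L_d$ into pieces and give each piece its own mollifier, so that the only arithmetic input is the following form of the large sieve.

\begin{lemma}\label{lma.c2}
For any complex numbers $a_n$,
$$
\bE_X\Abs{\sum_{n\leq N}a_n\chi_d(n)}^2\ll\Bigl(1+\frac{N^2}X\Bigr)\bE\Abs{\sum_{n\leq N}a_n\bbX(n)}^2.
$$
\end{lemma}

\begin{proof}
As a function of $D\in\bbZ$, the symbol $(\frac Dn)$ has period $4n$. So
$$
\sum_{n\leq N}a_n\Bigl(\frac Dn\Bigr)=\sum_\theta b_\theta e^{2\pi i\theta D},
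$$
where the frequencies $\theta$ are $1/(4N^2)$-separated modulo one. By the dual large sieve inequality \cite{Montgomery}, the sum of the squared moduli over $\abs{D}\leq2X$ is at most $(4X+1+4N^2)\sum\abs{b_\theta}^2$. Now $\sum\abs{b_\theta}^2$ is the mean square over a full period. By the Chinese remainder theorem, it equals the expectation on the right. Finally, $\bP_X$ is supported on $\asymp X$ integers.
\end{proof}

Applying the lemma to the $r$-th power of a sum over primes and using Khintchine's inequality, we get
\begin{equation}
\bE_X\Abs{\sum_{p\leq v}b_p\chi_d(p)}^{2r}\ll\Bigl(r\sum_{p\leq v}\abs{b_p}^2\Bigr)^r,\qquad v^r\leq\sqrt X,
\label{c1}
\end{equation}
with an absolute constant. We also note that $\bP_X(p\mid d)\ll1/p$.

We first deduce the theorem from Lemma~\ref{lma.c1}. The argument is a variant of the classical one behind zero density estimates.

\begin{proof}[Proof of Theorem~\ref{thm.b2}]
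(i) For $\Re z\geq0$,
$$
\log P_d(z)=\sum_{p\leq y}\frac{\chi_d(p)}{p^{1/2+z}}+\frac12\sum_{p\leq y}\frac1{p^{1+2z}}+O\Bigl(1+\sum_{p\mid d}\frac1p\Bigr).
$$
Since $\sum_{p\leq y}1/p=\log U+O(1)$, the estimates \eqref{b1} and \eqref{c1} give
\begin{equation}
\bE_X\bigl|\log\abs{P_d(z)/Q_d}\bigr|\ll\log(2+\abs{z}U).
\label{c2}
\end{equation}
If $F$ is analytic and of polynomial growth in $\Re z\geq0$, then
\begin{equation}
\log^+\abs{F(z)}\leq\int_{\bbR}\log^+\abs{F(it)}\,\Pi_z(t)\,dt,\qquad\Pi_z(t)=\frac{\Re z}{\pi\abs{z-it}^2},
\label{c3}
\end{equation}
for $\Re z>0$. Take $F=L_d/Q_d$. Lemma~\ref{lma.c1} and the identity $\int\sqrt{\abs{t}}\,\Pi_z(t)dt=\sqrt2\Re\sqrt z$ give the rest of (i).

(ii) Let $F(z)=y^z(L_d(z)/P_d(z)-1)$. The Dirichlet series of $L_d/P_d-1$ contains only terms with $n>y$. Thus $F$ is bounded for $\Re z\geq1$, and \eqref{c3} applies. Put $\delta=(\log\ell)^2/U$ and
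$$
J=\int_{\bbR}\log^+\abs{F(it)}\,\Pi_\delta(t)\,dt.
$$
By Lemma~\ref{lma.c1} and \eqref{c2}, $\bE_XJ\ll\log\ell$. Hence $J\leq\frac18\delta\log y$ for almost all $d$. If $\abs{\arg z}\leq\pi/4$ and $\abs{z}\geq\delta$, then $\abs{z-it}^2\geq\frac14(\delta^2+t^2)$, and so $\Pi_z\leq4\delta^{-1}(\Re z)\Pi_\delta$. Now \eqref{c3} gives $\abs{F(z)}\leq y^{\Re z/2}$, as required.
\end{proof}

\subsection{Lemmas on theta functions}

Fix $a\in\{0,1\}$ and put
$$
\phi(x)=x^{a+\frac12}e^{-x^2},\qquad\gamma(z)=\int_0^\infty\phi(x)x^{z-1}dx=\tfrac12\Gamma\Bigl(\frac{z+a+1/2}2\Bigr).
$$
For $\chi=\chi_d$ or $\chi=\bbX$, let
$$
g(u)=\sum_{n\geq1}\frac{\chi(n)}{\sqrt n}\phi(ne^{-u}),\quad u\in\bbR.
$$
The $n$-th term of the series for $g'(u)$ is $O(n^{-1/2}\exp(-\frac12n^2e^{-2u}))$. For $\chi=\bbX$, termwise Mellin inversion gives
\begin{equation}
g'(u)=\frac1{2\pi i}\int_{\Re z=1/U}z\bbL(z)\gamma(z)e^{zu}dz.
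\label{c4}
\end{equation}
We work with $g'$ rather than $g$ because of the factor $z$ here.

\begin{lemma}\label{lma.c3}
For $u\leq U+1$ we have $\bE_X\abs{g'(u)}^2\ll\ell^3$.
\end{lemma}

\begin{proof}
First let $\chi=\bbX$. We square \eqref{c4} and use Lemma~\ref{lma.b1} with $v=3/2$. The function $\gamma$ decays exponentially on vertical lines, and integrating $1/\abs{z_1+\overline{z_2}}$ produces a factor $\log U$. Thus $\bE\abs{g'(u)}^2\ll\ell$.

There are $O(N\log N)$ pairs $m,n\leq2N$ with $mn$ a square. So for $N\geq\ell\sqrt X$ the terms $N<n\leq2N$ of $g'(u)$ have mean square
$$
\ll(N^2/X)\exp(-N^2/(e^2X))\log N,
$$
both for $\bbX$ and, by Lemma~\ref{lma.c2}, for $\chi_d$. Summing dyadically, we find that the terms $n>\ell\sqrt X$ have mean square $O(1)$ in both cases. Lemma~\ref{lma.c2}, applied to the terms $n\leq\ell\sqrt X$, finishes the proof.
\end{proof}

Let $r=2\lceil\ell^2\rceil$ and $e_r(x)=\sum_{j=0}^rx^j/j!$. For real $x$,
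\begin{equation}
\tfrac12e^{x-x^2/r}\leq e_r(x)\leq e^x+2^{-r}e^{2\abs{x}}.
\label{c5}
\end{equation}
The upper bound follows by estimating the tail of the exponential series. For the lower bound, note that $e_r(x)\geq e^x$ for $x\leq0$, because $r$ is even. For $0\leq x\leq r/2$ we have $e^x-e_r(x)\leq(x/r)e^x\leq e^x/2$. For $x>r/2$ we have $e_r(x)\geq e_r(r/2)\geq e^{r/2}/2$.

For $\ell^4\leq T\leq2U$, define
$$
y_T=\exp(T/\ell^3),\qquad B_T=\sum_{p\leq y_T}\frac{\chi(p)}{\sqrt p},\qquad M_T=e_r(-B_T).
$$
Then $M_T$ is a linear combination of the $\chi(n)$ with $n\leq y_T^r\leq e^{T/4}$, and $M_T\ll X$.

\begin{lemma}\label{lma.c4}
Let $\ell^4\leq T\leq2U$ and $\tau\geq1$. Let $w$ be a smooth function supported in $[U-4T,U-T]$, with $w^{(j)}\ll(\tau/T)^j$ for $0\leq j\leq14$. Put $S(w)=\int g'(u)w(u)du$. Then
$$
\bE_X\abs{S(w)M_T}^2\ll\ell^7\tau^{28}/T.
$$
\end{lemma}

\begin{proof}
The terms of $S(w)$ with $n>e^{U-T/2}$ contribute $\ll T\sqrt X\exp(-e^T/4)\ll X^{-2}$, for every $\chi$. Without them, $S(w)M_T$ has length at most $\sqrt X$. By Lemma~\ref{lma.c2}, it is therefore enough to treat $\chi=\bbX$.

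Let $v=y_T$ and $\lambda=\log v=T/\ell^3$. Write $\bbL=A\,\bbL_v$, where $A(z)$ is the Euler product over $p\leq v$. Then $A$ and $M_T$ are independent of $\bbL_v$, and
$$
\abs{A(z)}^2\ll\lambda\exp\Bigl(2\Re\sum_{p\leq v}\bbX(p)p^{-\frac12-z}\Bigr).
$$
For real $b_p$ we have $\bE\exp(\sum b_p\bbX(p))\leq\exp(\frac12\sum b_p^2)$. So \eqref{c5} and \eqref{b1} yield
$$
\bE\abs{A(z)M_T}^2\ll\lambda\exp\Bigl(4\sum_{p\leq v}\frac{\abs{p^{-z}-1}}p\Bigr)+4^{-r}\lambda^{19}\ll\lambda(2+\lambda\abs{z})^8.
$$
On the line $\Re z=1/U$, integration by parts gives
$$
\int w(u)e^{zu}du\ll\tau^{14}T(2+T\abs{z})^{-14}.
$$
We now insert \eqref{c4} into $S(w)$ and square. We apply the Cauchy--Schwarz inequality to the factor involving $A$ and $M_T$, and Lemma~\ref{lma.b1} to the factor involving $\bbL_v$. Since $\gamma$ is bounded on the line and $\lambda\leq T$, this gives
$$
\bE\abs{S(w)M_T}^2\ll\frac{\tau^{28}}{\lambda^2}\iint\frac{T^2\,\abs{dz_1}\,\abs{dz_2}}{(2+T\abs{z_1})^2(2+T\abs{z_2})^2\abs{z_1+\overline{z_2}}}.
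$$
The region $\abs{z_1+\overline{z_2}}>1/T$ contributes $O(T)$ to the integral, and its complement contributes $O(T\log(2+U/T))$. The result is $O(\tau^{28}\lambda^{-2}T\ell)$, as claimed.
\end{proof}

\subsection{Proof of Lemma~\ref{lma.c1}}

For $\abs{t}\geq U$ it suffices to use the trivial bound $L_d(it)\ll X\abs{t}$ and the estimate $\bE_X\abs{B}\ll\sqrt\ell$. Assume that $\abs{t}\leq U$ and put $\tau=1+\abs{t}U$.

We treat positive and negative $d$ separately, taking $a=0$ and $a=1$ respectively. By the transformation law of the theta function \cite[Chapter~9]{Davenport}, $g$ is symmetric about $U_d=\frac12\log(\abs{d}/\pi)$, and $\int g(u)e^{-zu}du=\gamma(z)L_d(z)$ for all $z$. Note that $\abs{U_d-U}\leq1$. Using the symmetry and integrating by parts, we obtain
$$
\abs{\gamma(it)L_d(it)}\leq2\Abs{\int_{-\infty}^{U_d}g(u)e^{-itu}du}=2\Abs{\int_{-\infty}^{U_d}g'(u)\bigl(\Phi(u)-\Phi(U_d)\bigr)du},
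$$
where $\Phi(u)=\int_u^Ue^{-itv}dv$ and $\abs{\Phi(U_d)}\leq1$.

Choose a smooth $\psi\geq0$, supported in $[1,4]$, with $\sum_{j\in\bbZ}\psi(2^{-j}x)=1$ for $x>0$. Let $T$ run over the powers of two in $[\ell^4,2U]$, and put
$$
w_{T,0}(u)=\psi((U-u)/T),\qquad w_{T,1}(u)=w_{T,0}(u)\Phi(u)/T.
$$
These weights do not depend on $d$ and satisfy the hypotheses of Lemma~\ref{lma.c4}. We have $\sum_Tw_{T,0}=1$ on $[-U,U-4\ell^4]$, and the range $u<-U$ contributes $O(1)$ to the last integral. Hence
$$
\abs{\gamma(it)L_d(it)}\ll V\max\Bigl\{1,\max_T\frac{\sqrt T}{M_T}\Bigr\},
$$
where
$$
V=1+\ell^4\int_{U-4\ell^4}^{U+1}\abs{g'(u)}du+\sum_T\sum_{j=0,1}\sqrt T\,\abs{S(w_{T,j})M_T}.
$$
By Lemmas~\ref{lma.c3} and \ref{lma.c4},
$$
\bE_X\log V\leq\log\bE_XV\ll\log\ell+\log\tau.
$$
Put $v_T=\log(\ell^4U/T)$. Dividing by $Q_d$ and using \eqref{c5}, we get
\begin{multline*}
\log^+\Abs{\frac{\gamma(it)L_d(it)}{Q_d}}\leq\log V+O(\log\ell)+\bigl(-B-\tfrac12\log U\bigr)^+\\
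+\sum_T\bigl(B_T-B-\tfrac12v_T\bigr)^++\frac1r\sum_TB_T^2.
\end{multline*}
Each of the last three terms has mean $O(1)$. Indeed, $\sum_{y_T<p\leq y}1/p\leq v_T$ and $(x-v/2)^+\ll x^6/v^5$. So by \eqref{c1} for the sixth moment, the first sum has mean $\ll\sum_Tv_T^{-2}\ll1$. The term preceding it is handled in the same way. The last sum has $O(\ell)$ terms, each of mean $O(\ell)$, while $r\geq\ell^2$.

It remains to observe that $1/\abs{\gamma(it)}\ll e^{\abs{t}}$ and $\abs{t}+\log\tau\ll\sqrt{\abs{t}U}$.
\qed

\section{The model process: proof of Theorem~\ref{thm.b3}}\label{sec.d}

\subsection{Preliminaries}

In the strip $\abs{\Im s}\leq3/2$, the function $\kappa$ and each of its derivatives is $O(e^{-\abs{\Re s}})$. Thus $\xi(x)=-\int\kappa'(s-x)W(s)ds$ is analytic in $\abs{\Im x}<3/2$. By Fernique's theorem, its maximum on a compact subset of this strip has Gaussian tails. The functions $\kappa,\dots,\kappa^{(k)}$ are linearly independent, as one sees from their Fourier transforms. So for real $x$ the vector $(\xi(x),\dots,\xi^{(k)}(x))$ has a Gaussian density $\varphi$ on $\bbR^{k+1}$, independent of $x$.

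Let $f$ be a bounded analytic function in $\abs{\Im x}<3/2$, real on $\bbR$. Denote by $\Xi_k^f$ the function obtained from \eqref{b4} when $\xi$ is replaced by $\xi+f$, and write $v_j=(\xi+f)^{(j)}$. By induction, $\Xi_k^f$ is a polynomial of degree $k$ in the $v_j$, in which $v_0^k$ has coefficient $2^{-k}$. Moreover, there is a polynomial $q=q(v_0,\dots,v_{k-2})$ such that
\begin{equation}
2\Xi_k^f=v_{k-1}-q,\qquad2(\Xi_k^f)'=v_k-\sum_{j=0}^{k-2}v_{j+1}\partial_jq.
\label{d1}
\end{equation}
For $k=1$, $q$ is the constant $-1$. Conditioning on the lower derivatives, we see that $\Xi_k^f(x)$, $(\Xi_k^f)'(x)$ and the pair formed by them all have densities bounded in terms of $k$ alone.

For $\mu\in\bbR^{k+1}$, define
\begin{equation}
\rho(\mu)=\int_{\bbR^k}\Abs{v_k-\sum_{j=0}^{k-2}v_{j+1}\partial_jq}\,\varphi(v-\mu)\,dv_0\cdots dv_{k-2}\,dv_k,\qquad c_k=\rho(0),
\label{d2}
\end{equation}
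where $v_{k-1}=q$ in the integrand. The function $\rho$ is smooth and positive.

\subsection{Zeros in a short interval}

The next lemma adapts the standard arguments of Jensen, Bulinskaya and Kac--Rice; compare \cite{AW}.

\begin{lemma}\label{lma.d1}
Let $\abs{f}\leq b$ in the strip, where $b\geq1$, and let $F=\Xi_k^f$. Let $J\subset\bbR$ be a closed interval of length at most one. Let $N$ and $N'$ be the numbers of zeros of $F$ and $F'$ in $J$.
\begin{enumerate}[\rm (i)]
\item
We have $\bE\,2^{N/4}+\bE\,2^{N'/4}\ll b^{k/4}$.
\item
For $0<\eps<1$, the following holds with probability $1-O_b(\eps^{2/3})$. We have $\abs{F}>\eps$ at the endpoints of $J$, and every real $G\in C^1(J)$ with $\abs{G-F}+\abs{G'-F'}\leq\eps$ has exactly $N$ zeros in $J$, all simple.
\item
We have $\bE N=\int_J\rho(f(x),\dots,f^{(k)}(x))dx$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $x_0$ be the midpoint of $J$, and let $M$ be the maximum of $\abs{F}$ on the disc $\abs{x-x_0}\leq1$. Jensen's formula gives $2^N\leq M/\abs{F(x_0)}$. We have $\bE M^{1/2}\ll b^{k/2}$, and $\bE\abs{F(x_0)}^{-1/2}\ll1$ by the bound on the density. Now apply the Cauchy--Schwarz inequality. The same proof works for $F'$.

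(ii) The maximum of $\abs{F'}+\abs{F''}$ on $J$ has finite moments, so it is at most $\eps^{-1/6}$ with probability $1-O_b(\eps)$. Suppose that this is so, and that $\max\{\abs{F},\abs{F'}\}\leq\eps$ somewhere in $J$. Then $\max\{\abs{F},\abs{F'}\}\leq2\eps^{5/6}$ at some point of a fixed $\eps$-net of $J$ with $O(1/\eps)$ points. By the bound on the joint density, this has probability $O(\eps^{-1}\eps^{5/3})$. The condition at the endpoints fails with probability $O(\eps)$.

Outside these events, the functions $F+\theta(G-F)$, $0\leq\theta\leq1$, have only simple zeros in $J$ and none at the endpoints. So their number of zeros does not depend on $\theta$.

(iii) By (ii), almost surely
$$
N=\lim_{\eps\to0}\frac1{2\eps}\int_J\mathbf 1_{\{\abs{2F}<\eps\}}\abs{2F'}\,dx.
$$
The expression under the limit is at most $1+N'$, so by (i) we may take expectations. By \eqref{d1}, the expectation of $(2\eps)^{-1}\mathbf 1_{\{\abs{2F}<\eps\}}\abs{2F'}$ is the average over $\abs{s}<\eps$ of the integral in \eqref{d2}, taken with $v_{k-1}=q+s$ and $\mu=(f(x),\dots,f^{(k)}(x))$. That integral is continuous in $(s,\mu)$, which proves (iii).
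\end{proof}

\subsection{Putting the results together}

We need the following case of \cite[Theorem~21.1]{Billingsley}.

\begin{proposition}\label{prp.d2}
Let $(\omega_j)_{j\in\bbZ}$ be independent and identically distributed, and let $N_j=H((\omega_{i+j})_{i\in\bbZ})$ be real with finite variance. Suppose that there are functions $H_m$ of $\omega_{-m},\dots,\omega_m$ such that $\sum_m(\bE\abs{N_0-H_m}^2)^{1/2}<\infty$. Put $S_n=\sum_{0\leq j<n}(N_j-\bE N_j)$. Then $\sigma^2=\lim n^{-1}\Var S_n$ exists and is finite. If $\sigma>0$, then $\alpha\mapsto S_{\lfloor\alpha n\rfloor}/(\sigma\sqrt n)$ converges in law to Brownian motion in $D[0,1]$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm.b3}]
1) Lemma~\ref{lma.d1}(iii) gives $\bE Z_k(x)=c_kx$. By \eqref{b3}, $\xi(0)$ and $\xi'(0)$ are independent, with variances $1$ and $1/2$. Hence
$$
c_1=\frac{e^{-1/2}}{\sqrt{2\pi}}\,\bE\abs{\xi'(0)}=\frac{e^{-1/2}}{\sqrt{2\pi}}\cdot\frac1{\sqrt\pi}=\frac1{\pi\sqrt{2e}}.
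$$

2) Let $\omega_j$ encode the increments of $W$ on $[j,j+1]$, and let $N_j$ count the zeros of $\Xi_k$ there. Restricting the integral \eqref{b2} to $[-m,m]$ gives a function $\xi^{[m]}$. Let $N^{[m]}$ be the corresponding number of zeros in $[0,1]$.

By subharmonicity, the maximum of $\abs{\xi-\xi^{[m]}}^2$ on the disc $\abs{x-\frac12}\leq1$ has mean $O(e^{-2m})$. So with probability $1-O(e^{-m})$ we have $\abs{\xi-\xi^{[m]}}\leq e^{-m/2}$ and $\abs{\xi}\leq m$ on this disc. By Cauchy's estimates, $\Xi_k$ and $\Xi_k'$ then change by $O(m^ke^{-m/2})$ on $[0,1]$. Lemma~\ref{lma.d1}(ii) with $\eps=e^{-m/4}$ gives $\bP(N_0\neq N^{[m]})\ll e^{-m/6}$.

Put $H_m=\min\{N^{[m]},m\}$. In view of Lemma~\ref{lma.d1}(i), $\bE\abs{N_0-H_m}^2$ decays exponentially, so Proposition~\ref{prp.d2} applies. The same lemma shows that $\max_{0\leq j\leq\ell}N_j\ll\log\ell$ with probability $1-o(1)$, so rounding $\ell$ and $\alpha\ell$ to integers has no effect. It remains to prove that $\sigma>0$.

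3) We claim that $\rho(b,0,\dots,0)\to0$ as $b\to\infty$. This quantity is $\bE N$ for the constant function $f=b$ and $J=[0,1]$. Now $\Xi_k^f$ is a polynomial in $b$ with leading term $(b/2)^k$, and the maxima of its other coefficients on $J$ have finite moments. Hence $\bP(N>0)\ll b^{-k}$. Since $\bE N^2\ll b^{k/4}$, the claim follows from the Cauchy--Schwarz inequality. Fix $b$ with $\rho(b,0,\dots,0)\neq\rho(0)$.

4) For a positive integer $m$, let $f(x)=\frac b2\int_0^m\kappa(s-x)ds$. Since $\int\kappa=2$,
$$
\mu(x):=(f(x),\dots,f^{(k)}(x))=(b\mathbf 1_{[0,m]}(x),0,\dots,0)+O(e^{-\abs{x}}+e^{-\abs{x-m}}).
$$
It follows that
$$
\Delta:=\int_{\bbR}\bigl(\rho(\mu(x))-\rho(0)\bigr)dx=m\bigl(\rho(b,0,\dots,0)-\rho(0)\bigr)+O(1).
$$
Fix $m$ so large that $\Delta\neq0$. The random variables
$$
D_j=\exp\bigl(\tfrac b2(W(jm+m)-W(jm))-\tfrac18b^2m\bigr)-1
$$
are independent and identically distributed, with mean zero and finite variance. By the Cameron--Martin theorem, weighting by $1+D_j$ has the effect of adding $f(\cdot-jm)$ to $\xi$. So Lemma~\ref{lma.d1}(iii) gives
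$$
\bE\,Z_k(nm)D_j=\int_0^{nm}\bigl(\rho(\mu(x-jm))-\rho(0)\bigr)dx.
$$
This is at least $\abs{\Delta}/2$ in modulus for all but $O(1)$ of the indices $0\leq j<n$. Bessel's inequality now gives $\Var Z_k(nm)\gg n$, and so $\sigma_k:=\sigma>0$.
\end{proof}

\section{The coupling: proof of Theorem~\ref{thm.b4}}\label{sec.e}

\subsection{Preliminaries}

Let $\Omega$ and $\Omega'$ be the sets of complex numbers within distance $1/2$ and $1/4$ of $I$. For $x\in\Omega$ and $z=e^{-x}$ we have
$$
\abs{\arg z}\leq\tfrac12,\qquad Y^{100}/\log X\ll\abs{z}\ll Y^{-100}.
$$
By Theorem~\ref{thm.b2}(ii), for almost all $d$ we have $L_d(z)/P_d(z)=1+O(e^{-Y})$ for all $x\in\Omega$. In particular $L_d(z)\neq0$, and by Cauchy's estimates $zL_d'/L_d=zP_d'/P_d+O(e^{-Y})$ on $\Omega'$. Next,
$$
-2z\frac{P_d'}{P_d}(z)=A_d(x)+2z\sum_{p\leq y}\frac{\log p}{p^{1+2z}}+O\Bigl(\abs{z}+\abs{z}\sum_{p\mid d}\frac{\log p}p\Bigr),
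$$
where
$$
A_d(x)=\sum_{p\leq y}\frac{\chi_d(p)}{\sqrt p}\,\kappa(\log\log p-x).
$$
By the pole of $\zeta'/\zeta$ and Chebyshev's bound, the middle term is $1+O(\abs{z}+y^{-2\Re z})$. The sum over $p\mid d$ has mean $O(1)$. Thus, for almost all $d$,
\begin{equation}
\xi_d=A_d+O(Y^{-4})\quad\text{on }\Omega'.
\label{e1}
\end{equation}

We shall compare $A_d$ with \eqref{b2} by grouping the primes. Let $\eta=Y^{-10}$. Enlarge $I$ by $10\log Y$ at each end, and fill the result, up to a remainder shorter than $\eta$, by consecutive intervals $J_i=(s_i,s_i+\eta]$, $1\leq i\leq n$. Then $n\leq Y^{12}$. Let $\mathcal P_i$ be the set of primes with $\log\log p\in J_i$. All these primes satisfy
\begin{equation}
\exp(Y^{90})\leq p\leq p_*:=X^{Y^{-90}}.
\label{e2}
\end{equation}
Put
$$
m_i=\sum_{p\in\mathcal P_i}\frac1{p+1},\qquad u_i=\frac1{\sqrt{m_i}}\sum_{p\in\mathcal P_i}\frac{\chi_d(p)}{\sqrt p},\qquad g_i=\frac{W(s_i+\eta)-W(s_i)}{\sqrt\eta}.
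$$
By Mertens' theorem, $m_i=\eta+O(Y^{-90})$.

\subsection{Gaussian approximation}

Let $\wt\bbX$ be defined like $\bbX$, but with $\bP(\wt\bbX(p)=0)=1/(p+1)$. We use the standard orthogonality relation
\begin{equation}
\bE_X\chi_d(m)=\bE\,\wt\bbX(m)+O(mX^{-1/2}),\quad m\geq1;
\label{e3}
\end{equation}
see \cite[Section~4]{GS} or \cite[Section~3]{KLM} for a stronger form. As in \cite{KLM}, we pass from moments to characteristic functions.

\begin{lemma}\label{lma.e1}
There is a coupling of $d$ and $W$ such that $\max_i\abs{u_i-g_i}\leq\eta Y$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Let $\theta\in\bbR^n$ with $\abs{\theta}\leq Y^{20}$, and write $\theta\cdot u=\sum b_p\chi_d(p)$. Then
$$
\sum_p\frac p{p+1}b_p^2=\abs{\theta}^2,\qquad\abs{b_p}\leq\exp(-Y^{89}).
$$
Let $r=\lceil Y^{50}\rceil$, and expand $e^{i\theta\cdot u}$ by Taylor's formula up to order $2r-1$. By \eqref{c1} and \eqref{e2}, the remainder has mean modulus
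$$
\ll(2rY^{40})^r/(2r)!\leq e^{-r}.
$$
The same bound holds with $\wt\bbX$ in place of $\chi_d$. By \eqref{e3}, replacing $\chi_d$ by $\wt\bbX$ changes the mean of the Taylor polynomial by $O(p_*^{4r}X^{-1/2})=O(X^{-1/4})$. Finally,
$$
\bE\exp\Bigl(i\sum b_p\wt\bbX(p)\Bigr)=\exp\Bigl(-\tfrac12\abs{\theta}^2+O\Bigl(\sum b_p^4\Bigr)\Bigr).
$$
Since $Y\leq\ell$, these estimates show that
$$
\bE_Xe^{i\theta\cdot u}=e^{-\abs{\theta}^2/2}+O(\exp(-Y^{50})),\qquad\abs{\theta}\leq Y^{20}.
$$

Let $\nu$ and $\nu'$ be standard Gaussian vectors in $\bbR^n$, independent of $d$ and of $W$ respectively. By Fourier inversion, the densities of $u+\eta\nu$ and $g+\eta\nu'$ differ everywhere by
$$
\ll(2Y^{20})^n\exp(-Y^{50})+\int_{\abs{\theta}>Y^{20}}e^{-\eta^2\abs{\theta}^2/2}d\theta\ll\exp(-Y^{19}).
$$
Here we bounded the integral by $\exp(-Y^{20}/4)(4\pi/\eta^2)^{n/2}$. The cube $[-Y,Y]^n$ has volume at most $\exp(Y^{13})$, and it contains $g+\eta\nu'$ with probability $1-o(1)$. So the total variation distance between the two laws tends to zero.

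Couple the two vectors so that they are equal with probability $1-o(1)$, and then sample $(d,\nu)$ and $(W,\nu')$ from their conditional laws. All coordinates of $\nu$ and $\nu'$ are at most $Y/2$ in modulus with probability $1-o(1)$, and the lemma follows.
\end{proof}

\subsection{Putting the results together}

\begin{proof}[Proof of Theorem~\ref{thm.b4}]
We use the coupling of Lemma~\ref{lma.e1}, and put
$$
\wt A_d(x)=\sum_i\kappa(s_i-x)\sqrt{m_i}\,u_i,\qquad\wt\xi(x)=\sum_i\kappa(s_i-x)\sqrt\eta\,g_i.
$$
Let $x\in\Omega$. On $J_i$ we have $\kappa(s-x)-\kappa(s_i-x)\ll\eta e^{-\abs{s-\Re x}}$. Outside $\bigcup J_i$ we have $\abs{s-\Re x}\geq10\log Y-1$. Also $\sum1/p\ll1$ when $\log\log p$ is restricted to an interval of length one. Therefore \eqref{c1} and the It\^o isometry give
$$
\bE_X\abs{A_d(x)-\wt A_d(x)}^2+\bE\abs{\xi(x)-\wt\xi(x)}^2\ll Y^{-20}.
$$
We integrate over $\Omega$, which has area $O(Y)$, and use subharmonicity. It follows that, with probability $1-o(1)$, both differences are at most $Y^{-4}$ throughout $\Omega'$.

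With probability $1-o(1)$ we also have $\abs{g_i}\leq Y$ and $\abs{u_i-g_i}\leq\eta Y$ for all $i$. Since $\sum_i\abs{\kappa(s_i-x)}\ll1/\eta$, this implies $\wt A_d-\wt\xi\ll\sqrt\eta\,Y=Y^{-4}$ on $\Omega$. We combine these bounds with \eqref{e1} and the Gaussian tails of $\xi$. With probability $1-o(1)$,
$$
\xi_d=\xi+O(Y^{-4})\quad\text{and}\quad\abs{\xi}\leq\log Y\quad\text{on }\Omega'.
$$
By Cauchy's estimates and \eqref{b4}, we then have
$$
\abs{\Xi_{k,d}-\Xi_k}+\abs{\Xi_{k,d}'-\Xi_k'}\leq Y^{-3}\quad\text{on }I.
$$
Now apply Lemma~\ref{lma.d1}(ii), with $f=0$ and $\eps=Y^{-2}$, to each subinterval. The total probability of failure is $O(Y\cdot Y^{-4/3})$, and both assertions follow.
\end{proof}

\section{Proving Theorems~\ref{thm.a1} and \ref{thm.a2}}\label{sec.f}

\begin{proof}[Proof of Theorem~\ref{thm.a2}]
1) Put
$$
Y=100\log\ell,\qquad K=Y^{100},\qquad z_0=K/\log X.
$$
Apply Theorem~\ref{thm.b4} separately to the intervals
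$$
[\log K,Y]\quad\text{and}\quad[\ell-Y,\ell-\log K].
$$
In each of them the expected number of zeros of $\Xi_k$ is $O(Y)$. We conclude that, for almost all $d$, the function $L_d^{(k)}(e^{-x})$ has at most $Y^2$ zeros in these intervals, and
\begin{equation}
\abs{z^kL_d^{(k)}(z)}\geq Y^{-3}\abs{L_d(z)}\quad\text{for }z=z_0\text{ and }z=1/K.
\label{f1}
\end{equation}
These are statements about $d$ alone, so the two couplings play no further role.

2) We count the zeros of $L_d^{(k)}$ in $[0,z_0]$. The functional equation gives $\abs{L_d(-z)}\ll X^{\abs{z}}\abs{L_d(z)}$ for $\abs{z}\leq1/4$. So Theorem~\ref{thm.b2}(i) implies
$$
\bE_X\log^+\abs{L_d(z)/Q_d}\ll K
$$
on the whole circle $\abs{z}=8z_0$. The maximum of the subharmonic function $\log^+\abs{L_d/Q_d}$ on $\abs{z}\leq4z_0$ is at most three times its mean on that circle. Hence, for almost all $d$, we have $\abs{L_d}\leq Q_de^{K^2}$ on $\abs{z}\leq4z_0$, and therefore
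$$
\abs{z_0^kL_d^{(k)}(z)}\leq k!\,Q_de^{K^2},\qquad\abs{z}\leq3z_0.
$$
On the other hand, the two parts of Theorem~\ref{thm.b2} give $\abs{L_d(z_0)}\geq Q_de^{-K}$ for almost all $d$. We use \eqref{f1} and apply Jensen's formula in the disc $\abs{z-z_0}\leq2z_0$. It follows that $L_d^{(k)}$ has $O(K^2)$ zeros in $[0,z_0]$. This proves part (i).

3) We count the zeros in $[1/K,1/2]$. Let
$$
\Sigma=\{z:\abs{\arg z}\leq\pi/4,\ 1/(2K)\leq\abs{z}\leq2\}.
$$
By \eqref{c1}, the sum $\sum_{p\leq y}\chi_d(p)p^{-1/2-z}$ has mean square $O(K)$ for $\Re z\geq1/(6K)$. By subharmonicity, its maximum on $\Sigma$ has mean square $O(K^3)$. The higher prime powers contribute $O(K)$ to $\log P_d$. Together with Theorem~\ref{thm.b2}(ii), this shows that $\log\abs{L_d}=O(K^2)$ on $\Sigma$ for almost all $d$.

Consider $F(w)=L_d^{(k)}(w^{1/4})$ in the disc whose diameter is $[K^{-4}/2,1]$. By Cauchy's estimates, $\log^+\abs{F}\ll K^2$ in this disc. By \eqref{f1}, $\log^+(1/\abs{F(K^{-4})})\ll K^2$. Let $\varrho$ be the pseudohyperbolic distance of the disc. Jensen's formula gives
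$$
\sum_{F(w)=0}\bigl(1-\varrho(w,K^{-4})\bigr)\ll K^2.
$$
Each zero in $[K^{-4},1/16]$ contributes $\gg K^{-4}$ to this sum. Hence $L_d^{(k)}$ has $O(K^6)$ zeros in $[1/K,1/2]$.

4) Now apply Theorem~\ref{thm.b4}, with $\ell$ in the role of $Y$, to the interval
$$
I=[100\log\ell,\ell-100\log\ell].
$$
By steps 1)--3), for almost all $d$, only $O(K^6)$ of the zeros counted by $R_k(d)$ do not correspond to points of $I$. With probability $1-o(1)$, the function $\Xi_k$ has at most $(\log\ell)^2$ zeros in $[0,\ell]\setminus I$, by Markov's inequality. It also has $O(\log\ell)$ zeros in each subinterval of $I$, by Lemma~\ref{lma.d1}(i). Consequently, with probability $1-o(1)$,
\begin{equation}
\abs{R_k(d)-Z_k(\ell)}+\sup_{0\leq x\leq\ell}\abs{R_k(d;x)-Z_k(x)}\ll(\log\ell)^{600}.
\label{f2}
\end{equation}
The right side is $o(\sqrt\ell)$, so part (ii) follows from Theorem~\ref{thm.b3}.
\end{proof}

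\begin{proof}[Proof of Theorem~\ref{thm.a1}]
By \eqref{f2} and Theorem~\ref{thm.b3}, the law of $(R_k(d)-c_k\ell)/(\sigma_k\sqrt\ell)$ converges to the standard normal law. For $X<\abs{d}\leq2X$ we have $\log\log\abs{d}=\ell+o(1)$, so $\ell$ may be replaced by $\log\log\abs{d}$. The value of $c_1$ is given by Theorem~\ref{thm.b3}.
\end{proof}

\end{document}
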